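# The analytic structure of Coulomb wave functions at all collisions: a proof of Fock's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every eigenfunction of every atom is the sum of an everywhere convergent Fock series in the hyperradius and its logarithm. Fock proposed this for helium in 1954. More generally, we determine the analytic structure of every local solution of a many-body Coulomb Schrödinger equation at every collision, including nested collisions. In suitable charts it is a real analytic function of regular coordinates, of the successive ratios $s_i$ of cluster sizes, and of the quantities $s_i^2\log s_i$. We also prove that exact many-body *pseudorelativistic* eigenfunctions, their densities and their density matrices are real analytic away from collisions.

## 1. Introduction

Dall'Acqua, Fournais, Sørensen and Stockmeyer [1] proved that pseudorelativistic Hartree–Fock orbitals are real analytic away from the nucleus. Their paper belongs to a programme, begun by Kato [2], that aims to describe the exact many-electron wave function. This programme has had two basic gaps. In the non-relativistic theory, the analytic structure was unknown wherever three or more particles meet. In the pseudorelativistic theory, analyticity of the exact wave function was unknown even away from collisions. We close both gaps.

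### Previous results

Following Bartlett [3], Fock [4] proposed that helium eigenfunctions have the form

$$\psi(r\omega)=\sum_{k\ge0}\ \sum_{0\le j\le k/2}r^k(\log r)^j\,\psi_{kj}(\omega),\qquad r=|x|,\quad |\omega|=1. \tag{1.1}$$

Demkov and Ermolaev [5] extended the formal construction to more particles. To my knowledge, the best rigorous results are the following.

* **Fock series.** Improving on Macek [6], Morgan [7] constructed everywhere convergent Fock series solving the S-state helium equation, with no condition at infinity. He left open whether the physical eigenfunctions are of this form. See also [8, §1.1].
* **Two-particle collisions.** Fournais, M. and T. Hoffmann-Ostenhof and Sørensen [9] proved that $\psi=\psi^{(1)}+|x_i-x_j|\psi^{(2)}$, with analytic $\psi^{(1)},\psi^{(2)}$, where exactly two particles meet.
* **General collisions.** Only the first terms of an expansion were known [10, 11]. In particular, $\psi$ is an explicit factor, containing Fock's first logarithm, times a $C^{1,1}$ function [11]. There are also weighted bounds on higher derivatives [12, 13], which do not give an expansion.
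* **Densities.** The non-relativistic density and density matrix are analytic away from collisions [14, 15]. For exact pseudorelativistic eigenfunctions, Fournais and Sørensen [16] proved $C^\infty$ regularity.

### Setting

Let $\Sigma_a$ be finitely many affine subspaces of $\mathbb R^n$ of codimension three. Let $N_a$ be the normal space of $\Sigma_a$, and let $\pi_a$ be the orthogonal projection onto $N_a$. We consider any solution $\psi\in H^1_{\rm loc}(\Omega)$, on an open set $\Omega$, of

$$\Delta\psi=\Big(W(x)+\sum_a\frac{Z_a}{\operatorname{dist}(x,\Sigma_a)}\Big)\psi . \tag{1.2}$$

Here $Z_a\in\mathbb C$ and $W:\Omega\to\mathbb C$ is real analytic. After rescaling coordinates by the masses, (1.2) covers each spin component of each eigenfunction of any atom or molecule, with fixed or moving nuclei. Solutions are locally Lipschitz (Lemma 5).

To describe nested collisions, fix $x^0\in\Omega$ and put $\mathcal A_1=\{a:x^0\in\Sigma_a\}$. Given $\mathcal A_i$, put $Y_i=\sum_{a\in\mathcal A_i}N_a$. If $Y_i\ne\{0\}$, choose a unit vector $e_i\in Y_i$ and put

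$$\mathcal A_{i+1}=\{a\in\mathcal A_i:\pi_ae_i=0\}.$$

Thus $\mathcal A_{i+1}$ lists the pairs that remain in contact when the particles separate in the direction $e_i$. Since $e_i\perp Y_{i+1}$, we reach $Y_{L+1}=\{0\}$ for some $L\ge0$. We call $(x^0;e_1,\dots,e_L)$ a *flag*. Put $Y_0=\mathbb R^n$ and $X_i=Y_i\ominus Y_{i+1}$. The *chart* of the flag is

$$\beta(\xi,s)=x^0+\xi_0+\sum_{i=1}^L s_1\cdots s_i\,(e_i+\xi_i),\qquad \xi_i\in X_i,\quad s_i\ge0 .$$

### New results

**Theorem 1 (Fock's expansion).**

(a) *Let $x^0\in\Omega\cap\bigcup_a\Sigma_a$, and let $S$ be the unit sphere of $Y_1$. For small $\xi\in X_0$, small $r>0$ and all $\omega\in S$,*

$$\psi(x^0+\xi+r\omega)=\sum_{k\ge0}\ \sum_{0\le j\le k/2}r^k(\log r)^j\,\psi_{kj}(\omega,\xi).$$

*The coefficients are holomorphic in $\xi$ on a fixed complex neighbourhood of $0$, where $\|\psi_{kj}(\cdot,\xi)\|_{\operatorname{Lip}(S)}\le C^{k+1}$.*

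(b) *Suppose that $W$ is constant, $\bigcap_a\Sigma_a=\{0\}$, and $\Omega=\{|x|<R\}$ with $R\le\infty$. Take $x^0=0$. Then, for every $0<\rho<R$,*

$$\|\psi_{kj}\|_{\operatorname{Lip}(S)}\le C_\rho\,\rho^{-k}/j!\,.$$

*The series (1.1) converges to $\psi$ absolutely and uniformly on compact subsets of $\Omega$. In particular, every eigenfunction of an $N$-electron atom equals its Fock series on all of $\mathbb R^{3N}$.*

The Lipschitz norm includes the supremum norm. The coefficients $\psi_{kj}$ are themselves singular where subclusters collide. The next theorem resolves all these singularities at once.

**Theorem 2 (structure at all collisions).** *For every flag there are $\varepsilon>0$ and a function $F$, holomorphic near the origin, such that*

$$\psi(\beta(\xi,s))=F\big(\xi,\ s_1,\dots,s_L,\ s_1^2\log s_1,\dots,s_L^2\log s_L\big) \tag{1.3}$$

*on the box $|\xi_i|\le\varepsilon$, $0\le s_i\le\varepsilon$. Every compact subset of $\Omega$ is covered by the images of finitely many such boxes.*

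For example, let the three electrons of lithium approach the nucleus with $|x_3|\ll|x_2|\ll|x_1|\ll1$. Then $\psi$ is analytic in the directions $x_i/|x_i|$, the numbers $s_1=|x_1|$, $s_2=|x_2|/|x_1|$, $s_3=|x_3|/|x_2|$, and the $s_i^2\log s_i$. Logarithms cannot be omitted in general, since $r^2\log r$ occurs in the helium ground state [11].

**Corollary 3.** *For each closed ball $B\subset\Omega$, the function $\psi|_B$ is definable in the o-minimal structure $\mathbb R_{\rm an,exp}$. In particular, the nodal set $\{\psi=0\}\cap B$ is homeomorphic to a finite simplicial complex, and its complement in $B$ has finitely many components.*

The last theorem is the exact many-body counterpart of [1]. Let $m\ge0$, $\alpha>0$ and $0<Z_\ell\alpha<2/\pi$. Let the $R_\ell\in\mathbb R^3$ be finitely many distinct points. Define, as a form sum,

$$H=\sum_{j=1}^N\Big(\sqrt{-\Delta_j+m^2}-m-\sum_\ell\frac{Z_\ell\alpha}{|x_j-R_\ell|}\Big)+\sum_{i<j}\frac{\alpha}{|x_i-x_j|}.$$

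**Theorem 4.** *Let $\psi$ be any eigenfunction of $H$; the eigenvalue may be embedded. Then $\psi$ is real analytic where the $x_j$ differ from each other and from the nuclei. The density matrix*

$$\gamma(x,y)=\int_{\mathbb R^{3N-3}}\psi(x,x')\overline{\psi(y,x')}\,dx'$$

*is real analytic where $x\ne y$ and neither point is a nucleus. The density $\int|\psi(x,x')|^2dx'$ is real analytic away from the nuclei.*

We make no claim about pseudorelativistic expansions at the collisions themselves.

### Method

We use the Mellin transform, as in Kondrat'ev's theory of conical points [17], but estimate it at all its poles simultaneously. The main obstacle is the kinetic energy along the collision set, which loses too many derivatives for a direct iteration. We remove it by conjugating with a Bessel operator of Vekua's type [18]. Two exact identities then show that the conjugated potential is small in a majorant norm of the kind used by Wagschal [19]. Finally, we treat $s$ and $s^2\log s$ as independent complex parameters. This gives an equation of the same class, so the argument can be repeated at the next scale.

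The proof of Theorem 4 is independent of the rest. It uses Hunziker's distortions [20], which Jecko [21] applied to non-relativistic densities.

## 2. A class of equations with parameters

Let $Y$ be a Euclidean space with a finite, possibly empty, family of three-dimensional subspaces $N_a$. Let $z=(\xi,\lambda)$ consist of two finite, possibly empty, groups of complex variables. Write $D_\rho=\{z:\max_i|z_i|<\rho\}$. We study

$$\Delta_yu=Pu+Qu,\qquad P=\sum_i g_i(\lambda)\,\partial_{\xi_i}^2,\qquad Q=W(y,z)+\sum_a\frac{Z_a(\lambda)}{|\pi_ay|}. \tag{2.1}$$

The functions $g_i$, $Z_a$ and $W$ are holomorphic near the origin. No ellipticity in $\xi$ is assumed. A *solution germ on $Y$* is a holomorphic map $z\mapsto u(\cdot,z)$ from some $D_\rho$ to $H^1(\{|y|<\rho\})$ that satisfies (2.1).

We use two standard facts throughout. By Hardy's inequality, multiplication by $|\pi_ay|^{-1}$ is bounded from $H^1$ to $L^2$, on balls and on the unit sphere. By Cauchy's inequalities, a locally bounded map into one of our function spaces is holomorphic if it is holomorphic as a distribution-valued map. Constants $C$ may change from line to line.

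**Lemma 5.** *Let $u:D_\rho\to H^1(O)$ be a bounded holomorphic solution of (2.1) on a bounded open set $O$, with $g_i,Z_a,W$ bounded. For $O'\Subset O$ and $\rho'<\rho$,*

$$\sup_{D_{\rho'}}\|u\|_{\operatorname{Lip}(O')}\le C\sup_{D_\rho}\|u\|_{H^1(O)}.$$

*The constant depends only on the geometry and on the bounds for the coefficients.*

*Proof.* We use the factorization from [22]. Put $J=\frac12\sum_aZ_a(\lambda)|\pi_ay|$. Then $\Delta J=Q-W$, the gradient $\nabla J$ is bounded, and $J$ commutes with $P$. Hence $\phi=e^{-J}u$ satisfies

$$\Delta\phi=P\phi-2\nabla J\cdot\nabla\phi+(W-\nabla J\cdot\nabla J)\phi .$$

If $\phi$ is bounded in $W^{1,p}$, Cauchy's inequality bounds the right side in $L^p$ on a smaller polydisc. Interior elliptic estimates then bound $\phi$ in $W^{2,p}$ on a smaller set. Starting from $p=2$ and applying Sobolev embedding finitely many times gives a $C^1$ bound for $\phi$. ∎

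In particular, identities between solutions hold pointwise.

**Lemma 6 (tangential analyticity).** *Let $u$ be a solution germ on $Y$. Put $Y'=\sum_aN_a$ and $X=Y\ominus Y'$. Then $u(y'+t,z)$, with $y'\in Y'$ and $t\in X$, extends holomorphically in $t$. The extension is a solution germ on $Y'$, with $\xi$ replaced by $(\xi,t)$ and $P$ by $P-\Delta_t$. If $Y'=\{0\}$, it is simply a holomorphic function of $(t,z)$.*

*Proof.* We use the nested balls of Morrey and Nirenberg [23], shrinking the polydisc together with the ball. Fix a small $\rho\le1$. Let $|v|_\delta$ and $\|v\|_\delta$ be the suprema over $z\in D_{\rho-\delta}$ of the $L^2$ and $H^1$ norms of $v$ on $\{|y|<\rho-\delta\}$.

Suppose $v$ is holomorphic in $z$ with values in $H^1_{\rm loc}$, and $(\Delta-P-Q)v=f$. Then

$$\|v\|_{\delta+\epsilon}\le C\big(\epsilon^{-1}|v|_\delta+\epsilon|f|_\delta\big),\qquad \delta+\epsilon\le\rho/2. \tag{2.2}$$

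To see this, take a cutoff $\chi$ between the two balls with $|\nabla\chi|\le C/\epsilon$, and use

$$\int|\nabla(\chi v)|^2=\int|v\nabla\chi|^2-\operatorname{Re}\int\chi^2\bar v\,(Pv+Qv+f).$$

By Cauchy's inequality, the term containing $P$ is at most $C\epsilon^{-2}|v|_\delta^2$ for $z\in D_{\rho-\delta-\epsilon}$. By Hardy's inequality, the term containing $Q$ is at most $C|v|_\delta\|\chi v\|_{H^1}$, and can be absorbed. This proves (2.2).

The singular part of $Q$ does not depend on $t$. Applying (2.2) inductively to difference quotients shows that $\|\partial_t^\alpha u\|_\delta<\infty$ for all $\alpha$ and all $\delta>0$. Moreover,

$$(\Delta-P-Q)\partial_t^\alpha u=\sum_{0\ne\alpha'\le\alpha}\binom{\alpha}{\alpha'}\partial_t^{\alpha'}W\,\partial_t^{\alpha-\alpha'}u .$$

Fix an integer $M\ge1$. Put $\epsilon=\rho/(2M)$ and $b_k=\max_{|\alpha|=k}\|\partial_t^\alpha u\|_{k\epsilon}$ for $0\le k\le M$. We have $|\partial_t^{\alpha'}W|\le C^{|\alpha'|+1}\alpha'!$ and $\binom kj j!\le k^j\le\epsilon^{-j}$. So (2.2) gives

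$$b_k\le\sum_{j=1}^k(K/\epsilon)^j\,b_{k-j}\qquad(1\le k\le M),$$

with $K$ independent of $M$. By induction, $b_k\le(2K/\epsilon)^kb_0$. Taking $k=M$, we obtain

$$\|\partial_t^\alpha u\|_{\rho/2}\le(4K|\alpha|/\rho)^{|\alpha|}\,b_0 .$$

Sobolev embedding in $t$ turns this into bounds $C^{|\alpha|+1}\alpha!$ that are pointwise in $t$, with values in $H^1$ of a small ball in $Y'$. The Taylor series in $t$ therefore converges to $u$, uniformly in $z$. The equation extends to complex $t$ by the identity theorem. ∎

## 3. Convergence of nonresonant formal solutions

Assume $d=\dim Y\ge3$. Write $y=r\omega$ with $\omega$ in the unit sphere $S$, and put

$$\nu=\frac{d-2}2,\qquad\theta=r\partial_r,\qquad A=(-\Delta_S+\nu^2)^{1/2}=\sum_{l\ge0}(\nu+l)\Pi_l .$$

Here $\Pi_l$ projects onto the spherical harmonics of degree $l$. From now on, $\|\cdot\|_0$ is the norm of $\mathcal H^0=L^2(S)$, and $\|g\|_1=\|Ag\|_0$ is the norm of $\mathcal H^1=H^1(S)$. We have

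$$r^{\nu+2}(\Delta-P-Q)\,r^{-\nu}=\mathcal L:=\theta^2-A^2-r^2P-q,\qquad q=r^2Q=\sum_{k\ge1}r^kq_k(z).$$

The coefficient $q_1=\sum_aZ_a(\lambda)/|\pi_a\omega|$ is even in $\omega$. For $k\ge2$, the coefficient $q_k$ is the Taylor term of $W$ of degree $k-2$ in $y$. Fix $\rho\le1$ so small that, on $D_{2\rho}$, the $g_i$ are bounded and

$$\|q_k(z)\|_{\mathcal H^1\to\mathcal H^0}\le C(2\rho)^{-k}. \tag{3.1}$$

Define

$$\Gamma=\{\mu\in\mathbb C:\operatorname{Re}\mu\ge0,\ \operatorname{dist}(\mu,\nu+\mathbb Z)\ge\tfrac14\}.$$

Suppose $\mu\in\Gamma$ or $|\operatorname{Re}\mu|\le\frac14$. Then one of the numbers $|\mu\pm(\nu+l)|$ is at least $\nu+l$, and the other is at least $\frac14$. Both are at least $|\operatorname{Im}\mu|$. For these $\mu$ we therefore have

$$\|(\mu^2-A^2)^{-1}\|_{\mathcal H^0\to\mathcal H^1}\le4,\qquad\|(\mu^2-A^2)^{-1}\|_{\mathcal H^0\to\mathcal H^0}\le\frac{C}{(1+|\operatorname{Im}\mu|)^2}. \tag{3.2}$$

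**Lemma 7.** *Let $\mu\in\Gamma$. Let $w_k:D_\rho\to\mathcal H^1$ and $f_k:D_\rho\to\mathcal H^0$ be holomorphic, with $\|f_k(z)\|_0\le K^{k+1}$. Suppose that the formal series*

$$w=\sum_{k\ge0}r^{\mu+k}w_k,\qquad f=\sum_{k\ge0}r^{\mu+k}f_k$$

*satisfy $\mathcal Lw=f$. Then $\|w_k(z)\|_1\le C^{k+1}$ on $D_{\rho'}$. The constants $C$ and $\rho'>0$ depend only on $K$, $\rho$ and the equation, and not on $\mu$.*

*Proof.* Expand also in $z$, and work with formal series $v=\sum_{k,\alpha}r^{\mu+k}z^\alpha v_{k\alpha}$. Below, $\kappa$ stands for $\mu+k$, and $(c)_j=c(c+1)\cdots(c+j-1)$.

**Step 1: conjugation.** For $g$ independent of $r$, define

$$I(r^\kappa g)=\frac{r^{\kappa+1}}{\kappa+1}\,g,\qquad T(r^\kappa g)=\sum_{j\ge0}\frac{r^{\kappa+2j}P^jg}{4^j\,j!\,(\kappa+1)_j}.$$

The operator $T$ is invertible, because $T-1$ raises the power of $r$. It commutes with operators that act only on $\omega$. Neither $T$ nor $T^{-1}$ lowers the total degree $k+|\alpha|$. Hence the formal sums below are finite in each coefficient.

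Put $P_i=[P,z_i]$. This equals $2g_i\partial_{\xi_i}$ if $z_i=\xi_i$, and vanishes if $z_i$ is one of the variables $\lambda$. In both cases it commutes with $P$. We claim that

$$(\theta^2-r^2P)T=T\theta^2,\qquad Tr=rT\big(1-\tfrac14PI^2\big),\qquad Tz_i-z_iT=\tfrac14\,rTIP_i . \tag{3.3}$$

Apply each side to $r^\kappa g$. The first identity follows from $(\kappa+2j)^2-\kappa^2=4j(\kappa+j)$. The second follows from

$$\frac1{(\kappa+2)_j}=\frac1{(\kappa+1)_j}-\frac j{(\kappa+1)_{j+1}} .$$

The third follows from $[P^{j+1},z_i]=(j+1)P^jP_i$ and $(\kappa+1)_{j+1}=(\kappa+1)(\kappa+2)_j$.

The conjugates of multiplication by $r$ and by $z_i$ are therefore

$$\tilde r:=T^{-1}rT=r\big(1-\tfrac14PI^2\big)^{-1},\qquad\tilde z_i:=T^{-1}z_iT=z_i-\tfrac14\,\tilde rIP_i . \tag{3.4}$$

The operator $T$ fixes series that do not depend on $z$. Consequently

$$\tilde q:=T^{-1}qT=\sum_{k\ge1,\ \alpha}\tilde r^k\tilde z^\alpha q_{k\alpha},\qquad\tilde f:=T^{-1}f=\sum_{k,\alpha}\tilde r^k\tilde z^\alpha(r^\mu f_{k\alpha}).$$

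Let $G=(\theta^2-A^2)^{-1}$, acting on each coefficient. By (3.3), the series $v=T^{-1}w$ satisfies $v=G\tilde qv+G\tilde f$. Since $G\tilde q$ raises the power of $r$,

$$v=\sum_{i\ge0}(G\tilde q)^iG\tilde f . \tag{3.5}$$

**Step 2: estimates.** For small $b>0$ and $\iota\in\{0,1\}$, define

$$[v]_\iota=\sum_{k,\alpha}b^{2k+|\alpha|}\,\frac{k!\,|\alpha|!}{(k+|\alpha|)!}\,\|v_{k\alpha}\|_\iota .$$

In these norms, multiplication by $r$ has norm at most $b^2$, and multiplication by $z_i$ has norm at most $b$. So multiplication by $g_i$ is bounded uniformly for small $b$.

The operator $I\partial_{z_i}$ sends $r^{\mu+k}z^\alpha$ to $\alpha_i(\mu+k+1)^{-1}r^{\mu+k+1}z^\alpha/z_i$. If $\alpha_i\ne0$, the ratio of the new weight to the old one is $b(k+1)/|\alpha|$. Since $|\mu+k+1|\ge k+1$, this operator has norm at most $b$.

Thus $PI^2$ has norm $O(b^2)$ and $IP_i$ has norm $O(b)$. By (3.4), for small $b$,

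$$\|\tilde r\|\le2b^2,\qquad\|\tilde z_i\|\le2b .$$

Cauchy's inequalities bound the norms of $q_{k\alpha}$ and $f_{k\alpha}$ by $C^{k+|\alpha|+1}$. Each term of $\tilde q$ contains a factor $\tilde r$. We may therefore fix $b$, independently of $\mu$, so that $[\tilde qv']_0\le\frac18[v']_1$ for every series $v'$, and $[\tilde f]_0\le C$. By (3.2), $[Gv']_1\le4[v']_0$. Now (3.5) gives $[v]_1\le C$.

**Step 3: return to $w$.** Since $(k+|\alpha|)!\le2^{k+|\alpha|}k!\,|\alpha|!$, the coefficient $v_k(z)$ of $r^{\mu+k}$ is holomorphic on $D_{b/4}$, with $\|v_k\|_1\le C^{k+1}$. On $D_{b/8}$, Cauchy's inequalities give

$$\|P^jv_k\|_1\le C^{k+j+1}(2j)!\,.$$

Also $4^jj!\,|(\kappa+1)_j|\ge4^j(j!)^2\ge(2j)!$. Inserting these bounds in $w=Tv$ proves the lemma. ∎

## 4. Resolving one scale

**Proposition 8.** *Let $u$ be a solution germ on $Y$, with $\dim Y\ge3$. There are holomorphic maps $u_{kj}$ from a fixed polydisc to $\mathcal H^1$, with $\|u_{kj}\|_1\le C^{k+1}$, such that for small $r$*

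$$u(r\omega,z)=\sum_{k\ge0}\ \sum_{0\le j\le k/2}r^k(\log r)^j\,u_{kj}(\omega,z). \tag{4.1}$$

*On $O=\{\frac12<|y|<2\}$, define*

$$U(y;z,s,\eta)=\sum_{k\ge0}\ \sum_{0\le j\le k/2}s^{k-2j}|y|^k\big(\eta+s^2\log|y|\big)^j\,u_{kj}(y/|y|,z).$$

*Then $U$ is holomorphic near $(z,s,\eta)=0$, with values in $H^1(O)$. For small $s>0$,*

$$U(y;z,s,s^2\log s)=u(sy,z). \tag{4.2}$$

*For all small complex $(z,s,\eta)$,*

$$\Delta_yU=s^2PU+\Big(s^2W(sy,z)+\sum_a\frac{sZ_a(\lambda)}{|\pi_ay|}\Big)U . \tag{4.3}$$

*Proof.* Decrease $\rho$ so that $u$ is bounded from $D_{2\rho}$ to $H^1(\{|y|<\rho\})$. All bounds below are uniform in $z$, after shrinking the polydisc a fixed finite number of times.

**Step 1: the Mellin transform.** Choose $\chi\in C_c^\infty([0,\rho))$ equal to $1$ on $[0,\rho/2]$, and put $w=r^\nu\chi(r)u$. Hardy's inequality gives $\int_0^\rho\|w\|_1^2\,dr/r\le C$. Moreover,

$$\mathcal Lw=f:=r^{\nu+2}[\Delta,\chi]u,$$

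and $f$ is square integrable and supported in $\rho/2\le r\le\rho$.

The transform $\hat w(\mu)=\int_0^\infty r^{-\mu}w\,dr/r$ is holomorphic for $\operatorname{Re}\mu<0$. By the Cauchy–Schwarz inequality,

$$\|\hat w(\mu)\|_1\le C\rho^{-\operatorname{Re}\mu} \tag{4.4}$$

for $\operatorname{Re}\mu\le-\frac14$. The transform $\hat f$ is entire, and $\|\hat f(\mu)\|_0\le C(2/\rho)^{\operatorname{Re}\mu}$ for $\operatorname{Re}\mu\ge-1$. Taking the Fourier transform of the equation in $\log r$ gives

$$(\mu^2-A^2)\hat w(\mu)=h(\mu):=P\hat w(\mu-2)+\sum_{i\ge1}q_i\hat w(\mu-i)+\hat f(\mu). \tag{4.5}$$

The sum converges by (3.1) and (4.4).

Equation (4.5) continues $\hat w$ meromorphically to $\mathbb C$, one unit strip at a time, and holomorphically in $z$. Its poles lie in $\nu+\mathbb N_0$. By (3.2) and (4.5), the bound (4.4) persists for $\operatorname{Re}\mu\le0$.

**Step 2: exponential bounds.** Take $\mu\in\Gamma$ with $\operatorname{Re}\mu\le1$. By (4.5), the formal series $\sum_{k\ge0}r^{\mu+k}\hat w(\mu+k)$ solves the equation of Lemma 7, with

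$$f_k=\hat f(\mu+k)+\sum_{i>k}q_i\hat w(\mu+k-i)+\mathbf 1_{\{k\le1\}}P\hat w(\mu+k-2).$$

Here $\hat w$ is evaluated only at points with nonpositive real part. Hence (3.1) and (4.4) give $\|f_k\|_0\le K^{k+1}$ on $D_\rho$, uniformly in $\mu$. Lemma 7 yields

$$\|\hat w(\mu)\|_1\le C^{1+\operatorname{Re}\mu}\qquad\text{for all }\mu\in\Gamma . \tag{4.6}$$

Insert (4.4) and (4.6) in the right side of (4.5), and use the second bound in (3.2). For $\mu\in\Gamma$, and also for $-\frac14\le\operatorname{Re}\mu\le0$, we obtain

$$\|\hat w(\mu)\|_0\le C^{1+\operatorname{Re}\mu}(1+|\operatorname{Im}\mu|)^{-2}. \tag{4.7}$$

**Step 3: inversion.** We have

$$w(r)=\frac1{2\pi i}\int_{\operatorname{Re}\mu=-1/4}r^\mu\hat w(\mu)\,d\mu .$$

By (4.7), we may move the contour to the line $\operatorname{Re}\mu=M+\frac14$ for any $M\in\mathbb N$. This line lies in $\Gamma$, because $2\nu\in\mathbb Z$. The integral over it is $O((Cr)^M)$ in $\mathcal H^0$. For small $r$, this tends to zero as $M\to\infty$. So $w$ is minus the sum of all the residues.

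Let $c_{kj}$ be the coefficient of $\sigma^{-j-1}$ in the Laurent series of $\hat w(\nu+k+\sigma)$, for $j\ge0$. We have proved (4.1), apart from the restriction $j\le k/2$, with $u_{kj}=-c_{kj}/j!$. Cauchy's formula and (4.6) give

$$\|u_{kj}\|_1\le\frac{4^{-j}}{j!}\max_{|\sigma|=1/4}\|\hat w(\nu+k+\sigma)\|_1\le C^{k+1}. \tag{4.8}$$

**Step 4: the powers of the logarithm.** We show by induction on $j$ that the poles at $\nu+2j$ and $\nu+2j+1$ have order at most $j+1$. At $\mu=\nu+k+\sigma$,

$$(\mu^2-A^2)^{-1}=\frac{\Pi_k}{2(\nu+k)\sigma}+\text{a term holomorphic at }\sigma=0 .$$

Assume that all poles to the left of $\nu+2j$ have order at most $j$. For $j=0$ there are no such poles. Then $h$ has a pole of order at most $j$ at $\nu+2j$. So $\hat w$ has order at most $j+1$ there, and $c_{2j,j}$ lies in the range of $\Pi_{2j}$. In particular, $c_{2j,j}$ is even in $\omega$.

At $\nu+2j+1$, the function $h$ has order at most $j+1$. Its coefficient of $\sigma^{-j-1}$ is $q_1c_{2j,j}$. This function is even, so $\Pi_{2j+1}$ annihilates it. Hence $\hat w$ again has order at most $j+1$. This completes the induction and proves (4.1).

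**Step 5: the function $U$.** For $|s|<\epsilon$ and $|\eta|<\epsilon^2$, the terms of $U$ with a given $k$ have total $H^1(O)$ norm at most $C(C\epsilon)^k$. So $U$ is holomorphic, and (4.2) follows from (4.1). By scaling, (4.3) holds on the curve $\eta=s^2\log s$, $s>0$.

Pair the difference of the two sides of (4.3) with a test function, for fixed $z$. This gives a holomorphic germ $g(s,\eta)$ that vanishes on the curve. Write $g(s,s^2\tau)=\sum_ks^kp_k(\tau)$, where the $p_k$ are polynomials. If $g\ne0$, let $p_k$ be the first nonzero one. Then

$$s^{-k}g(s,s^2\log s)=p_k(\log s)+o(1)\qquad(s\downarrow0).$$

The right side is nonzero for small $s$, a contradiction. So $g=0$, which proves (4.3). ∎

**Remark.** If $\dim Y=3$, then $q_1$ does not depend on $\omega$. By induction, the residue of $h$ at $\nu+k$ then contains only spherical harmonics of degree less than $k$, and all poles are simple. So an isolated two-particle collision produces no logarithms, in agreement with [9].

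## 5. Proofs of Theorem 1(a), Theorem 2 and Corollary 3

The function $\psi(x^0+\cdot)$ is a solution germ on $\mathbb R^n$ without parameters, because the Coulomb terms with $a\notin\mathcal A_1$ can be absorbed into $W$. By Lemma 6,

$$u_0(y,\xi_0)=\psi(x^0+\xi_0+y)$$

is a solution germ on $Y_1$, with $P=-\Delta_{\xi_0}$.

**Proof of Theorem 1(a).** Apply Proposition 8 to $u_0$, and call the coefficients $\psi_{kj}$. By (4.3) and Lemma 5, $U$ is bounded in $\operatorname{Lip}(S)$ on a polydisc. On $S$ we have $U=\sum s^{k-2j}\eta^j\psi_{kj}$. Cauchy's inequalities give the stated bounds. ∎

**Proof of Theorem 2.** For $i=0,\dots,L$, we construct a solution germ $u_i$ on $Y_{i+1}$ whose singular terms are indexed by $\mathcal A_{i+1}$. Its parameters are

$$\xi=(\xi_0,\dots,\xi_i),\qquad\lambda=(s_1,\eta_1,\dots,s_i,\eta_i).$$

For small real $\xi$, small $s_l>0$ and $\eta_l=s_l^2\log s_l$, it will satisfy

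$$u_i(y;\xi,\lambda)=\psi\Big(x^0+\xi_0+\sum_{l=1}^is_1\cdots s_l(e_l+\xi_l)+s_1\cdots s_i\,y\Big). \tag{5.1}$$

We already have $u_0$. Given $u_{i-1}$, with $i\le L$, let $U$ be the function supplied by Proposition 8. Consider (4.3) near $y=e_i$. The Coulomb terms with $\pi_ae_i\ne0$ are analytic there, and we absorb them into $W$. The other terms are indexed by $\mathcal A_{i+1}$ and are invariant under translation by $e_i$.

Hence $U(e_i+\cdot)$ is a solution germ on $Y_i$, with $(s,\eta)=(s_i,\eta_i)$ appended to $\lambda$. The coefficients of $s_i^2P$ depend only on this enlarged $\lambda$, as (2.1) requires. Lemma 6 now gives the germ

$$u_i(y)=U(e_i+\xi_i+y),\qquad\xi_i\in X_i,\quad y\in Y_{i+1}.$$

Identity (5.1) follows from (4.2).

Since $Y_{L+1}=\{0\}$, the germ $F=u_L$ is a holomorphic function of the parameters. This proves (1.3) for $s_i>0$. Continuity gives it for $s_i\ge0$.

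For the covering statement, fix a box for each flag. Consider an initial segment $(x^0;e_1,\dots,e_i)$, and write $e_0=x^0$. We claim that finitely many flags extending it have the following property: the images of their boxes under

$$(\xi,s)\mapsto e_i+\xi_i+\sum_{l>i}s_{i+1}\cdots s_l(e_l+\xi_l)$$

cover a neighbourhood of $e_i$ in $Y_i$.

We argue by induction on $\dim Y_{i+1}$. If $Y_{i+1}=\{0\}$, then $X_i=Y_i$ and the claim is clear. Otherwise, the induction hypothesis applies to each unit vector $e_{i+1}\in Y_{i+1}$. Finitely many of the resulting neighbourhoods cover the unit sphere of $Y_{i+1}$. Every point of $Y_i$ near $e_i$ has the form $e_i+\xi_i+s_{i+1}\omega$, with $\omega$ on that sphere and with $\xi_i$ and $s_{i+1}\ge0$ small. This proves the claim. The case $i=0$ and compactness finish the proof. ∎

**Proof of Corollary 3.** The structure $\mathbb R_{\rm an,exp}$ is generated over the real field by the exponential function and the restrictions of analytic functions to compact cubes. It is o-minimal [24]. Choose the boxes in Theorem 2 so small that the arguments of $F$ stay in a compact cube inside its domain.

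The graph of $\psi|_B$ is the intersection of $B\times\mathbb C$ with a finite union of images of boxes, under maps $(\xi,s)\mapsto(\beta(\xi,s),F(\xi,s,s^2\log s))$. It is therefore definable. In an o-minimal expansion of the real field, definable sets have finitely many components, and compact definable sets admit finite triangulations [25]. ∎

## 6. Global convergence: proof of Theorem 1(b)

We need an improvement of Hardy's inequality for spherical harmonics.

**Lemma 9.** *If $\varphi$ is a spherical harmonic of degree $l$ on $S^{d-1}$, then*

$$\int_S\frac{|\varphi|^2}{|\pi_a\omega|^2}\le(2l+d-2)\int_S|\varphi|^2 .$$

*Proof.* Regard $\varphi$ as a homogeneous harmonic polynomial. Write $y=(y',y'')$ with $y'=\pi_ay$, and put $\varrho=|y'|$. The components of $\varphi$ with different angular momenta in $y'$ are harmonic, and are orthogonal for both integrals. We may therefore assume that $\varphi$ has a single angular momentum $l'$ in $y'$.

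Then $\varphi$ is a sum of homogeneous harmonic polynomials of degree $l'$ in $y'$, each multiplied by a polynomial in $(\varrho^2,y'')$. Hence

$$\Delta(\varphi\log\varrho)=\frac{(2\varrho\partial_\varrho+1)\varphi}{\varrho^2}=\frac{(2l'+1)\varphi}{\varrho^2}+g,\qquad\Delta(\varphi\log r)=\frac{(2l+d-2)\varphi}{r^2},$$

where $g$ is zero or a polynomial of degree $l-2$. These identities hold as distributions, since $\log\varrho\in W^{2,1}_{\rm loc}$.

The function $\varphi\log(\varrho/r)$ is homogeneous of degree $l$. Its Laplacian on $S$ is thus in the range of $\Delta_S+l(l+d-2)$, and pairs to zero with $\bar\varphi$. So does $g$. Therefore

$$(2l'+1)\int_S|\varphi|^2\varrho^{-2}=(2l+d-2)\int_S|\varphi|^2 .\qquad∎$$

Let $\mu=\nu+k+\sigma$ with $|\sigma|=\frac14$. Lemma 9 and the Cauchy–Schwarz inequality give

$$\|q_1(\mu^2-A^2)^{-1}g\|_0\le C\sum_l\frac{\sqrt{l+1}\ \|\Pi_lg\|_0}{|k+\sigma-l|\,(k+l+1)}\le\frac{C\|g\|_0}{\sqrt{k+1}} . \tag{6.1}$$

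The same bound holds with $q_1$ replaced by the constant $W$.

Under the hypotheses of (b), there are no parameters $z$, and $q=rq_1+r^2W$. Fix $0<\rho<\rho_1<R$. In Step 1 of Proposition 8, now take $\chi\in C_c^\infty([0,R))$ equal to $1$ on $[0,\rho_1]$. This changes $\hat w$ by an entire function, so the $\psi_{kj}$ are unchanged. Equation (4.5) becomes

$$(\mu^2-A^2)\hat w(\mu)=h(\mu)=q_1\hat w(\mu-1)+W\hat w(\mu-2)+\hat f(\mu),$$

with $\|\hat f(\mu)\|_0\le C\rho_1^{-\operatorname{Re}\mu}$ for $\operatorname{Re}\mu\ge0$.

Put $h_k=\max_{|\sigma|=1/4}\|h(\nu+k+\sigma)\|_0$. By (6.1),

$$h_k\le Ck^{-1/2}(h_{k-1}+h_{k-2})+C\rho_1^{-k}\qquad(k\ge2).$$

Since $k^{-1/2}\to0$, the sequence $\rho_1^kh_k$ is bounded. By (3.2) and the first inequality in (4.8),

$$\|\psi_{kj}\|_1\le C\rho_1^{-k}\,4^{-j}/j!\,.$$

To pass to Lipschitz norms, choose $\delta\in(0,\frac12)$ with $(1+\delta)\rho<\rho_1$. Consider

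$$\widetilde U(y;s,\tau)=\sum_{k,j}s^k|y|^k(\tau+\log|y|)^j\,\psi_{kj}(y/|y|).$$

This series converges in $H^1(\{1-\delta<|y|<1+\delta\})$ for $|s|\le\rho$ and all $\tau\in\mathbb C$. Its norm is at most $Ce^{|\tau|/4}$. For small $(s,\tau)$ it equals $U(y;s,s^2\tau)$, so it satisfies (4.3) throughout, by the identity theorem.

The coefficients of (4.3) do not involve $\tau$. Lemma 5, applied for each fixed $(s,\tau)$, therefore gives $\|\widetilde U\|_{\operatorname{Lip}(S)}\le Ce^{|\tau|/4}$. On $S$ we have $\widetilde U=\sum s^k\tau^j\psi_{kj}$. For $j\ge1$, Cauchy's inequality on $|s|=\rho$, $|\tau|=4j$ gives

$$\|\psi_{kj}\|_{\operatorname{Lip}(S)}\le C\rho^{-k}e^j(4j)^{-j}\le C\rho^{-k}/j!\,.$$

For $j=0$, take $\tau=0$.

For $k\ge1$ we have $\sum_jr^k|\log r|^j/j!\le\max(r^{k-1},r^{k+1})$. So (1.1) converges absolutely and uniformly on compact subsets of $\Omega$. It also converges locally uniformly for complex $r$ near $(0,R)$.

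Fix $\omega\notin\bigcup_a\Sigma_a$. Both the sum of the series and $\psi(r\omega)$ are real analytic in $r\in(0,R)$. They agree for small $r$, hence for all $r$. By continuity they agree for every $\omega$. ∎

## 7. The pseudorelativistic operator: proof of Theorem 4

Let $H\psi=E\psi$. By [26, Proposition 2.2] and Kato's inequality $|x|^{-1}\le\frac\pi2\sqrt{-\Delta}$, the form of $H$ is closed and bounded below on $H^{1/2}=H^{1/2}(\mathbb R^{3N})$; see [16, §1]. Choose $c$ so that the form $\mathfrak h$ of $H+c$ is coercive on $H^{1/2}$.

By [27, Theorem 7.12], the one-particle kinetic form is

$$\iint\overline{(u(x)-u(y))}\,(v(x)-v(y))\,\mathcal K(|x-y|)\,dx\,dy,\qquad\mathcal K(\zeta)=\frac{m^2K_2(m\zeta)}{4\pi^2\zeta^2}. \tag{7.1}$$

Here $K_2$ is the modified Bessel function. For $m=0$, the kernel is $\mathcal K(\zeta)=1/(2\pi^2\zeta^4)$. In both cases $\mathcal K$ is holomorphic for $\operatorname{Re}\zeta>0$. Since $|K_2(\zeta)|\le K_2(\operatorname{Re}\zeta)\le2(\operatorname{Re}\zeta)^{-2}$, it satisfies $|\mathcal K(\zeta)|\le C(\operatorname{Re}\zeta)^{-4}$.

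**Step 1: a holomorphic family.** Let $b_1,\dots,b_M\in\mathbb R^3$ be distinct points, none of them a nucleus. Choose real $\chi_i\in C_c^\infty(\mathbb R^3)$, equal to $1$ near $b_i$, with disjoint supports that avoid the nuclei. For small $t=(t_1,\dots,t_M)\in\mathbb C^{3M}$, put

$$\phi_t(x)=x+\sum_i\chi_i(x)t_i,\qquad\Phi_t(x_1,\dots,x_N)=(\phi_t(x_1),\dots,\phi_t(x_N)).$$

For real $t$ these maps are diffeomorphisms, and $\phi_t$ fixes the nuclei. Let $j_t$ and $J_t$ be their Jacobian determinants. Define

$$d_t(x,y)=\big((\phi_t(x)-\phi_t(y))\cdot(\phi_t(x)-\phi_t(y))\big)^{1/2},$$

using the bilinear dot product and the principal square root. The $\chi_i$ are Lipschitz. Hence $d_t(x,y)$ is holomorphic in $t$ and equals $|x-y|(1+O(|t|))$, uniformly for $x\ne y$.

For real $t$, put $\mathfrak h_t(u,v)=\mathfrak h(u\circ\Phi_t^{-1},v\circ\Phi_t^{-1})$. Change variables in (7.1) and in the Coulomb terms. Every distance is replaced by the corresponding $d_t$, and factors $j_t$ appear in the measures.

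The resulting formula makes sense for small complex $t$. Its kinetic kernels are bounded by $C|x-y|^{-4}$, and its potentials are bounded by constant multiples of the Coulomb potentials. By (7.1) with $m=0$ and Kato's inequality, it defines a holomorphic family of bounded operators

$$H_t:H^{1/2}\to H^{-1/2}.$$

Since $H_0=H+c$ is invertible, $H_t^{-1}$ exists and is holomorphic for small $t$.

**Step 2: a differential equation in $t$.** For real $t$, put $\psi_t=\psi\circ\Phi_t$. The eigenvalue equation becomes $H_t\psi_t=(E+c)J_t\psi_t$, that is,

$$\psi_t=G_t\psi_t,\qquad G_t=(E+c)H_t^{-1}J_t:\ H^{-1/2}\to H^{1/2}. \tag{7.2}$$

Let $\partial_\iota$ denote differentiation in a scalar component $t^\iota$ of $t$. The chain rule gives

$$\partial_\iota\psi_t=B_{\iota,t}\psi_t,\qquad B_{\iota,t}=\big((D\Phi_t)^{-1}\partial_\iota\Phi_t\big)\cdot\nabla .$$

The coefficients of $B_{\iota,t}$ are holomorphic in $t$, and are bounded together with all their spatial derivatives. So $B_{\iota,t}:H^{1/2}\to H^{-1/2}$ is a holomorphic family.

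Composition with $\Phi_t$ is uniformly bounded on $H^{1/2}$. Approximating $\psi$ by test functions therefore shows that $t\mapsto\psi_t$ is continuous in $H^{1/2}$ and $C^1$ in $H^{-1/2}$, with the derivative above. By (7.2), it is then $C^1$ in $H^{1/2}$, and

$$\partial_\iota\psi_t=\Lambda_\iota(t)\psi_t,\qquad\Lambda_\iota(t)=\partial_\iota G_t+G_tB_{\iota,t}.$$

The operators $\Lambda_\iota(t)$ are bounded on $H^{1/2}$ and holomorphic in $t$. Thus $\psi_t=v(1)$, where

$$v'(\tau)=\sum_\iota t^\iota\Lambda_\iota(\tau t)\,v(\tau),\qquad v(0)=\psi .$$

The Picard series for this equation converges uniformly for small complex $t$. Hence $t\mapsto\psi_t\in H^{1/2}$ extends holomorphically.

**Step 3: conclusion.** Suppose the translates $t\mapsto g(\cdot+t)\in L^1(B)$ of a function $g$ extend holomorphically near $t=0$, for some ball $B$. Then $\|\partial^\kappa g\|_{L^1(B)}\le C^{|\kappa|+1}\kappa!$ for all multi-indices $\kappa$. By Sobolev embedding, $g$ is real analytic in $B$. We apply this three times.

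First take $M=N$. Near $(b_1,\dots,b_N)$ we have $\psi_t(x)=\psi(x+t)$. So $\psi$ is analytic there.

Next take $M=2$. For $x$ near $b_1$, $y$ near $b_2$ and real $t$, a change of variables gives

$$\gamma(x+t_1,y+t_2)=\int\psi_t(x,x')\,\overline{\psi_{\bar t}(y,x')}\,\prod_{k=2}^Nj_t(x_k)\,dx' .$$

The right side is holomorphic in $t$ with values in $L^2(dx\,dy)$. So $\gamma$ is analytic near $(b_1,b_2)$.

Finally take $M=1$ and $y=x$. For $x$ near $b_1$, the same integral is the density at $x+t$. It is holomorphic in $t$ with values in $L^1(dx)$. So the density is analytic near $b_1$. ∎
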